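# Beyond the forward approximation: the Bethe lattice threshold for Anderson localization on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

**The forward approximation places the Anderson transition at $W_c/g=2eK\ln(W_c/2g)$. With $K$ the connective constant, this is also the best proved threshold for complete localization on $\mathbb Z^d$, $d\ge3$. We prove that at large connectivity $2e$ can be replaced by $4$, whatever the loops of the graph. On $\mathbb Z^3$ the method lowers the rigorous bound on $W_c/g$ from $100.6$ to $78$. A matching proof of delocalization determines the critical disorder of the Bethe lattice with box disorder to all orders in $1/\ln K$.**

## 1 Introduction

In a strong random potential, a particle can only travel along chains of resonant sites. Locating the Anderson transition means weighing the rarity of these chains against the number of available paths. Take hopping $g$, site energies uniform in $[-W/2,W/2]$, and $K$ ways to continue a path at each step. The lecture notes of Scardicchio and Thiery [1] carry out this estimate in the self-consistent and forward approximations (FWA), and find in both cases

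$$\frac{W_c}{g}=2eK\ln\frac{W_c}{2g}.\tag{1}$$

Two sites are enough to see what (1) misses. Set $g=1$ and $\lambda=W/2$. The amplitude of a path is a product of locators $\Gamma$, one per site. At the band center $|\Gamma|$ has roughly the density $1/(\lambda\Gamma^2)$ above $1/\lambda$, so its mean diverges logarithmically. On a tree, however, two consecutive sites $x,u$ contribute

$$\Gamma_x\Gamma_u=\frac{\Gamma_u}{\epsilon_x-a-\Gamma_u},$$

where $a$ collects the energy and the other branches. This product saturates when $|\Gamma_u|$ exceeds $\lambda$. Cutting off the logarithm there gives a weight $2\ln\lambda/\lambda$ per step, which turns $2e$ into $4$. This is the "best estimate" of Anderson [2], recovered on the Bethe lattice in [3].

Does the saturation survive in the presence of loops? The denominator now reads $\epsilon_x-a-t^2\Gamma_u$, where the effective hopping $t$ sums all routes from $x$ to $u$. Interference can make $t$ arbitrarily small, and we have no control on its distribution. Our main observation is that no such control is needed. A resonance that is hidden from the self-energy by a factor $t^2$ is also transmitted with a factor $t$, and the gain outweighs the loss.

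This leads to a proof that the threshold of the tree is, at large connectivity, an upper bound for graphs with loops. We also determine that threshold:

$$\frac{W_c}{g}=4K\ln\frac{W_c}{2g}+\frac{\pi^2K^2g}{3W_c}+O(K^{3/5}).\tag{2}$$

Sec. 2 defines the model, reviews earlier work and states the results. Sec. 3 sets up a self-avoiding walk expansion that keeps track of the self-energy. Sec. 4 extracts the localization threshold from it. Sec. 5 proves delocalization on the Bethe lattice.

## 2 Anderson localization on a graph

### 2.1 The model

**Definition.** On a connected, countable, simple graph with degrees at most $\Delta$, we consider

$$H=-g\sum_{\langle xy\rangle}\big(|x\rangle\langle y|+|y\rangle\langle x|\big)+\sum_x\epsilon_x|x\rangle\langle x|.$$

The $\epsilon_x$ are iid with a density $\rho\le 1/W$. We assume that $\rho$ is unimodal, meaning that each set $\{\rho>r\}$ is an interval. This covers Gaussian and Cauchy disorder, as well as *box disorder*, which is uniform on $[-W/2,W/2]$. From now on $g=1$ and $\lambda:=W/2$.

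Let $c_n(x)$ count the self-avoiding walks (SAWs) of length $n$ starting at $x$. We write $\mu>0$ for any upper bound on the connective constant $\lim_n(\sup_xc_n(x))^{1/n}$. On the Bethe lattice of degree $K+1$ one can take $\mu=K$.

**Diagnostics.** For a bounded open interval $I$, the eigenfunction correlator is

$$Q(x,y;I):=\sup_{|f|\le1}|\langle x|f(H)1_I(H)|y\rangle|.$$

We speak of *complete localization* if there is $\alpha>0$ such that, for all $I$,

$$\sup_x\sum_ye^{\alpha\,{\rm dist}(x,y)}\,\mathbb E\,Q(x,y;I)<\infty.\tag{3}$$

This bounds the spreading of wave packets uniformly in time. By the RAGE theorem it implies that the spectrum is almost surely pure point [4]. For box disorder, $W_c$ is the infimum of the $W_0$ such that the spectrum is almost surely pure point for all $W>W_0$.

### 2.2 What is known

**Graphs with loops.** Building on the fractional moment method [5], Schenker [6] proved complete localization on $\mathbb Z^d$ above the threshold (1), with $K=\mu$. Closely related bounds for general graphs are due to Tautenhahn [7]. To our knowledge this is still the best threshold for $d\ge3$; see also [8]. Recent preprints [9] obtain absolutely continuous spectrum at weak disorder for $d\ge3$, and pure point spectrum at every disorder for $d=2$.

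**Trees, rigorous results.** Aizenman and Warzel [10] found a nearly sharp delocalization criterion for potentials supported on all of $\mathbb R$. Using it, Bapst [11] obtained the leading order of the threshold, with the constant $4$, for Lipschitz densities. Aggarwal and Lopatto [12] proved the existence of mobility edges at large $K$ for regular unbounded potentials. These results rely on the absence of loops and do not cover box disorder.

**Trees, predictions.** The formula $W_c=4K\ln(W_c/2)$ is quoted as exact in [1] and derived at large $K$ in [13]; see [14] for a review. A variant with an additional term $4/W_c$ was argued in [15] to be accurate to order $K^{-1/2}$. Eq. (2) shows that both have a relative error of order $1/\ln^2K$. As far as we recall, a heuristic first correction of this type already occurs in [3] and in the numerical section of [11], and we claim no priority for it as a prediction.

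### 2.3 What is shown here

**Result A: an explicit threshold.** *Let $\lambda\ge6$ and $\delta=8\Delta/(\lambda(\lambda+2))$. Complete localization holds if, for some $\kappa\in(0,1/3]$,*

$$\frac{(1+\delta)(\lambda+1)^\kappa-(\lambda+2)^{-\kappa}}{\kappa}+\frac{\pi^2(1+\delta)\mu}{8\lambda}<\frac\lambda\mu.\tag{4}$$

To describe large connectivities, we introduce

$$\Phi(\lambda):=\ln\lambda+\sqrt{\ln^2\lambda+\frac{\pi^2}{12}},\qquad\text{so that}\qquad\Phi=2\ln\lambda+\frac{\pi^2}{12\,\Phi}.\tag{5}$$

Since $\Phi'(\lambda)\le2/\lambda$, we have

$$\frac{d}{d\lambda}\big(\lambda-K\Phi(\lambda)\big)\ge\frac12\qquad\text{for }\lambda\ge4K.\tag{6}$$

For $K\ge2$ we also have $\Phi(4K)>4$. Hence $\lambda=K\Phi(\lambda)$ has a unique solution $\lambda_*(K)\ge4K$, and $\lambda_*(K)\sim2K\ln K$. Below, $C$ and the constants in $O(\cdot)$ are universal, and $C$ may change from line to line.

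**Result B: large connectivity.** *For $\mu$ larger than a universal constant, complete localization holds whenever $\lambda\ge\Delta$ and*

$$\lambda\ge\lambda_*(\mu)+C\mu^{3/5}.$$

On $\mathbb Z^d$, taking $\mu=2d-1$ gives $W_c\le(8+o(1))\,d\ln d$. The bound of [6] is $(4e+o(1))\,d\ln d$.

**Result C: sharpness.** *Consider box disorder on the Bethe lattice, with $K$ large enough and*

$$K\le\lambda\le\lambda_*(K)-C\sqrt{K\ln K}.$$

*Then almost surely $(-\sqrt\lambda,\sqrt\lambda)$ belongs to the spectrum, which is purely absolutely continuous there.*

Together, B and C give $W_c=2\lambda_*(K)+O(K^{3/5})$ on the Bethe lattice, which is (2). In particular, as a bound in terms of $\mu$, Result B cannot be improved at any order in $1/\ln\mu$.

## 3 A locator expansion that remembers the self-energy

### 3.1 Some properties of the resolvent

**Removing one site.** Fix a real energy $E$, a finite set $\Lambda$ and a target site $y\in\Lambda$. Let $G_\Lambda=(H_\Lambda-E)^{-1}$ be the resolvent of the restriction of $H$ to $\Lambda$, extended by zero. It exists almost surely, because the determinant is a nonzero polynomial in the site energies.

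For $x\in\Lambda$, write $|b_x\rangle=\sum_{u\sim x}|u\rangle$ and set

$$\sigma_\Lambda(x):=E+\langle b_x|G_{\Lambda\setminus x}|b_x\rangle,\qquad|\phi_{\Lambda,x}\rangle:=|x\rangle+G_{\Lambda\setminus x}|b_x\rangle,\qquad S_\Lambda(x):=\langle\phi_{\Lambda,x}|y\rangle.$$

None of these depends on $\epsilon_x$, and $S_\Lambda(y)=1$. Block inversion gives

$$G_\Lambda=G_{\Lambda\setminus x}+\frac{|\phi_{\Lambda,x}\rangle\langle\phi_{\Lambda,x}|}{\epsilon_x-\sigma_\Lambda(x)}.\tag{7}$$

**Removing a neighbour.** Take $x\ne y$ and $\Omega=\Lambda\setminus x$, and abbreviate $S=S_\Lambda(x)$. For each neighbour $u\in\Omega$ of $x$, put

$$\Gamma_u:=\frac1{\epsilon_u-\sigma_\Omega(u)},\qquad S_u:=S_\Omega(u),\qquad t_u:=\langle b_x|\phi_{\Omega,u}\rangle.$$

Applying (7) to $G_\Omega$ at the site $u$, we find

$$S=\sum_{u'}\Gamma_{u'}S_{u'},\qquad S=r_u+t_u\Gamma_uS_u,\qquad\sigma_\Lambda(x)=a_u+t_u^2\Gamma_u.\tag{8}$$

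Here the sum runs over the neighbours of $x$ in $\Omega$, $r_u=\langle b_x|G_{\Omega\setminus u}|y\rangle$, and $a_u=E+\langle b_x|G_{\Omega\setminus u}|b_x\rangle$.

The quantities $r_u,a_u,t_u,S_u$ and $\sigma_\Omega(u)$ are all independent of $\epsilon_u$. The effective hopping $t_u$ is a rational function of the site energies that tends to $1$ when they all go to infinity. It is therefore almost surely nonzero.

The proofs in [6, 7] iterate the first identity in (8). We will use all three.

### 3.2 Dark resonances

Fix $s=1-\kappa\in(0,1)$ and a cutoff $L\ge1$. We call the neighbour $u$ *dark* if $|t_u|<1$ and $|\Gamma_u|>L$. Define

$$c(t,\Gamma):=\begin{cases}|t|^s&\text{if }|t|<1\text{ and }|\Gamma|>L,\\1&\text{otherwise,}\end{cases}\qquad\qquad\delta:=\frac{\Delta}{\lambda L}.$$

**A pointwise inequality.** We have

$$|S|^s\le\sum_uc(t_u,\Gamma_u)\,|\Gamma_uS_u|^s+\sum_u1_{\{u\text{ dark}\}}\,|r_u|^s.\tag{9}$$

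If no neighbour is dark, this follows from the first identity in (8) and $|a+b|^s\le|a|^s+|b|^s$. If some $u$ is dark, the second identity shows that the two terms carrying this $u$ already bound $|S|^s$.

**The remainder.** Given all other site energies, the event $|\Gamma_u|>L$ has probability at most $1/(\lambda L)$. When $|t_u|<1$, we also have $|r_u|^s\le|S|^s+|\Gamma_uS_u|^s$. Therefore

$$\mathbb E\big[1_{\{u\text{ dark}\}}|r_u|^s\big]\le\frac{\mathbb E\big[1_{\{|t_u|<1\}}|r_u|^s\big]}{\lambda L}\le\frac{\mathbb E|S|^s+\mathbb E|\Gamma_uS_u|^s}{\lambda L}.$$

Suppose that $x$ has at most $\Delta-1$ neighbours in $\Lambda$. Summing over $u$ and using $|S|^s\le\sum_u|\Gamma_uS_u|^s$, we obtain

$$\sum_u\mathbb E\big[1_{\{u\text{ dark}\}}|r_u|^s\big]\le\delta\sum_u\mathbb E|\Gamma_uS_u|^s.\tag{10}$$

**One step of the expansion.** We call a measurable function $w:\mathbb R\to[0,1]$ a *weight of rate $q$* if, for all real $\sigma$, $a$ and $t\neq0$,

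$$\int dv\,\rho(v)\,|\Gamma|^s\big[c(t,\Gamma)\,w(a+t^2\Gamma)+\delta\big]\le q\,w(\sigma),\qquad\Gamma=\frac1{v-\sigma}.\tag{11}$$

Given such a weight, set

$$F_\Lambda(x):=\mathbb E\big[w(\sigma_\Lambda(x))\,|S_\Lambda(x)|^s\big].$$

Multiply (9) by $w(\sigma_\Lambda(x))$ and take expectations. In the first sum we insert the third identity of (8). In the second we use $w\le1$ and (10). This gives

$$F_\Lambda(x)\le\sum_u\mathbb E\Big[|S_u|^s|\Gamma_u|^s\big(c(t_u,\Gamma_u)\,w(a_u+t_u^2\Gamma_u)+\delta\big)\Big]\le q\sum_uF_\Omega(u).\tag{12}$$

The last step is (11), applied in the term $u$ to the integral over $\epsilon_u$. The loops enter only through $a_u$ and $t_u$, and (11) holds for all their values.

### 3.3 From self-avoiding walks to localization

**Iteration.** Each $u$ in (12) has lost its neighbour $x$, so it has at most $\Delta-1$ neighbours in $\Omega$. We can thus iterate until the walk gets stuck, where $F=0$, or reaches $y$, where $F\le1$. The process ends because $\Lambda$ is finite.

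For the first step, where $x$ may have $\Delta$ neighbours, we keep only the term $\delta$ in (11). This gives $\mathbb E|\Gamma_uS_u|^s\le(q/\delta)F_\Omega(u)$. Hence, for all $\Lambda$, $E$ and $x\ne y$,

$$\mathbb E|S_\Lambda(x)|^s\le\frac1\delta\sum_{{\rm SAW}\ \pi:x\to y}q^{|\pi|}.\tag{13}$$

**Link with the eigenfunctions.** We use the interpolation argument of [4, 16]. Let $E_j$ and $P_j$ be the eigenvalues and eigenprojections of $H_\Lambda$, and put

$$Q_s(x,y):=\sum_{E_j\in I}P_j(x,x)^{1-s}|P_j(x,y)|^s.$$

Since $|P_j(x,y)|^2\le P_j(x,x)P_j(y,y)$, the finite-volume correlator obeys

$$Q_\Lambda(x,y;I)=\sum_{E_j\in I}|P_j(x,y)|\le\tfrac12\big[Q_s(x,y)+Q_s(y,x)\big].$$

Now regard $\sigma=\sigma_\Lambda(x)$ and $S$ as functions of $E$, and note that $\sigma'\ge1$. By (7), the eigenvalues with $P_j(x,x)\ne0$ are the roots of $\sigma(E)=\epsilon_x$. Taking residues gives $P_j(x,x)=1/\sigma'(E_j)$ and $P_j(x,y)=S(E_j)/\sigma'(E_j)$. The change of variables $\epsilon_x=\sigma(E)$ then yields

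$$\int d\epsilon_x\,\rho(\epsilon_x)\,Q_s(x,y)=\int_IdE\,\rho(\sigma(E))\,|S(E)|^s.$$

Combining this with (13) and $\rho\le1/(2\lambda)$, we get for $x\ne y$

$$\mathbb E\,Q_\Lambda(x,y;I)\le\frac{|I|}{2\lambda\delta}\sum_{{\rm SAW}\ \pi:x\to y}q^{|\pi|}.\tag{14}$$

As $\Lambda$ exhausts the graph, $H_\Lambda\to H$ in the strong resolvent sense. The supremum defining $Q$ can be restricted to continuous $f$ with compact support in $I$, so $Q\le\liminf Q_\Lambda$. By Fatou's lemma, (14) also holds for $Q$.

We conclude that *a weight of rate $q<1/\mu$ implies complete localization*, with any $\alpha>0$ such that $e^\alpha q\mu<1$.

## 4 Estimation of the localization threshold

### 4.1 Construction of the weight

On trees, Bapst [11] bounded a transfer operator by means of test functions. We do the same for (11), where we must in addition control $a$ and $t$.

**Parameters.** Take $\kappa\le1/3$, a number $m\in[7,\lambda+1]$, and $L=(m+1)/8$. Define

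$$J_*(\sigma):=\frac12\int_{-\lambda}^\lambda\frac{dv}{(1+|v-\sigma|)^s},\qquad J_*(0)=\frac{(\lambda+1)^\kappa-1}\kappa,$$

$$I_+:=\int_{\lambda+1}^\infty\frac{J_*(x)\,dx}{(1+x)^{1+\kappa}},\qquad I_-:=\int_m^{\lambda+1}\frac{J_*(0)-J_*(x)}{(1+x)^{1+\kappa}}\,dx.$$

Let $\Theta\ge\max(0,I_+-I_-)$, and suppose that $\Psi>0$ satisfies

$$\Psi\ge A+\frac{(1+\delta)\Theta}\Psi,\qquad A:=\frac{(1+\delta)(\lambda+1)^\kappa-(\lambda+2)^{-\kappa}}\kappa.\tag{15}$$

We show that *there is then a weight of rate $\Psi/\lambda$*.

In terms of $\beta:=\Psi-(1+\delta)J_*(0)$, condition (15) reads

$$\beta\ge\frac{1-(\lambda+2)^{-\kappa}}\kappa+\frac{(1+\delta)\Theta}\Psi+\frac\delta\kappa.\tag{16}$$

In particular $\beta>0$. The weight is

$$w:=\frac{\beta R+(1+\delta)J}\Psi,\qquad R(\sigma):=2\lambda\sup_{|v-\sigma|<1}\rho(v),\qquad J(\sigma):=\lambda\int_{|v-\sigma|\ge1}\frac{\rho(v)\,dv}{|v-\sigma|^s}.$$

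**Comparison with a centered box.** Let $f^*$ denote the symmetric decreasing rearrangement of $f\ge0$. We use two classical facts [17].

- *Bathtub principle.* If $0\le k\le1$ and $\int k\le2r$, then $\int fk\le\int_{-r}^rf^*$.
- *Riesz inequality.* For nonnegative functions, $\iint f_1(\sigma)f_2(v-\sigma)f_3(v)\,d\sigma\,dv$ does not decrease when all three are rearranged.

We have $0\le R\le1$. By unimodality, each set $\{R>r\}$ is longer than $\{2\lambda\rho>r\}$ by at most $2$, so $\int R\le2(\lambda+1)$. Hence $\int fR\le\int_{-\lambda-1}^{\lambda+1}f^*$.

The rearrangement of $|p|^{-s}1_{\{|p|\ge1\}}$ is $(1+|p|)^{-s}$, so the bathtub principle gives $J\le J_*(0)$. A convolution of symmetric decreasing functions is symmetric decreasing. The Riesz inequality, followed by the bathtub principle for $2\lambda\rho^*$, therefore gives $\int fJ\le\int f^*J_*$.

It follows that $w\le1$ and

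$$\int fw\le\int f^*w_*,\qquad w_*:=\frac{\beta\,1_{[-\lambda-1,\lambda+1]}+(1+\delta)J_*}\Psi.\tag{17}$$

The function $w_*$ is symmetric decreasing, with $w_*(0)=1$. We also set $\hat w:=\max(w_*,1_{[-m,m]})$.

**Eliminating the shift $a$.** Split the integral in (11) at $|v-\sigma|=1$. In the outer region we use $cw\le1$. In the inner region we bound $\rho$ by $R(\sigma)/(2\lambda)$ and integrate over $\Gamma$. The left side of (11), multiplied by $\lambda$, is then at most

$$(1+\delta)J(\sigma)+R(\sigma)\Big[B(a,t)+\frac\delta\kappa\Big],\qquad B(a,t):=\frac12\int_{|\Gamma|>1}\frac{c(t,\Gamma)\,w(a+t^2\Gamma)}{|\Gamma|^{1+\kappa}}\,d\Gamma.\tag{18}$$

The factor multiplying $w$ in $B$ is even, and nonincreasing in $|\Gamma|>1$. Rearranging it just closes the gap $[-1,1]$. After an affine change of variables, (17) gives

$$B(a,t)\le\hat B(t):=\int_0^\infty\frac{c(t,1+x)\,\hat w(t^2x)}{(1+x)^{1+\kappa}}\,dx.$$

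**Eliminating the hopping $t$.** We claim that $\hat B(t)\le\hat B(1)$, so that the tree value $t=1$ is the worst case. For $|t|\ge1$ this is the monotonicity of $\hat w$.

Let $0<t<1$. On the half-line, $\hat w$ is a mixture of indicators $1_{[0,r]}$ with $r\ge m$, so it suffices to treat one of them. Put $X=1+r\ge8L$. Since $1+r/t^2\le X/t^2$, the contribution of this indicator is at most

$$\int_1^{X/t^2}\frac{c(t,z)\,dz}{z^{1+\kappa}}=\frac{1-L^{-\kappa}}\kappa+\frac{t^{1-\kappa}L^{-\kappa}-t^{1+\kappa}X^{-\kappa}}\kappa,$$

with equality at $t=1$. The right side is nondecreasing on $(0,1]$ as soon as $(X/L)^\kappa\ge\frac{1+\kappa}{1-\kappa}$. This holds because the convex function $\ln\frac{1+\kappa}{1-\kappa}$ agrees with $\kappa\ln8$ at $\kappa=0$ and $\kappa=1/3$. The claim follows.

**Closing the inequality.** By the definition of $\hat w$,

$$\hat B(1)=\frac{1-(\lambda+2)^{-\kappa}}\kappa+\frac{(1+\delta)(I_+-I_-)}\Psi.$$

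Then (16) gives $B(a,t)+\delta/\kappa\le\beta$. The bound (18) is thus at most $\Psi w(\sigma)$, which is (11) with $q=\Psi/\lambda$.

### 4.2 Explicit threshold

Write $(1-z)^\kappa=1-\kappa\sum_{n\ge1}d_nz^n$. The coefficients $d_n=\frac1n\prod_{j=1}^{n-1}(1-\kappa/j)$ are positive and satisfy

$$\frac{1-\kappa(1+\ln n)}n\le d_n\le\frac1n.$$

For $x\ge\lambda$ and $z=\lambda/(1+x)$,

$$J_*(x)=\frac{(1+x+\lambda)^\kappa-(1+x-\lambda)^\kappa}{2\kappa}=(1+x)^\kappa\sum_{n\text{ odd}}d_nz^n.$$

Integrating term by term gives

$$I_+\le\sum_{n\text{ odd}}\frac1{n^2}=\frac{\pi^2}8.\tag{19}$$

Choose $m=\lambda+1$, so that $I_-=0$, and take $\Theta=\pi^2/8$. If (4) holds, then (15) holds for some $\Psi$ slightly below $\lambda/\mu$. This proves Result A.

**Hypercubic lattices.** We use $\Delta=2d$ and the rigorous bounds on the connective constants from [18], rounded up. Substitution in (4) gives the following values.

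| $d$ | $\mu$ | $\lambda$ | $\kappa$ | left side of (4) | $\lambda/\mu$ | new bound on $W_c$ | bound of [6] |
|---|---|---|---|---|---|---|---|
| 3 | 4.74 | 39 | 0.10 | $<8.16$ | $>8.22$ | **78** | 100.6 |
| 4 | 6.81 | 61 | 0.07 | $<8.85$ | $>8.95$ | **122** | 163.4 |
| 5 | 8.87 | 84 | 0.06 | $<9.38$ | $>9.47$ | **168** | 228.2 |
| 6 | 10.89 | 107 | 0.05 | $<9.80$ | $>9.82$ | **214** | 296.0 |

Once (4) holds, it holds for all larger $\lambda$, because its left side divided by $\lambda$ is decreasing. Indeed, $(\lambda+1)^\kappa-(\lambda+2)^{-\kappa}$ is concave and positive at $\lambda=0$, while the remaining terms decrease.

### 4.3 Threshold at large connectivity

We now keep the term $I_-$. For $0\le x\le\lambda$ and $M=\lambda+1$,

$$J_*(0)-J_*(x)=\frac{2M^\kappa-(M+x)^\kappa-(M-x)^\kappa}{2\kappa}=M^\kappa\sum_{n\text{ even}}d_n\Big(\frac xM\Big)^n.$$

For $m\le x\le\lambda$ we have $(1+x)^{1+\kappa}\le M^\kappa x(1+1/m)$. Hence

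$$I_-\ge\frac m{m+1}\sum_{n\text{ even}}\frac{d_n}n\,\frac{\lambda^n-m^n}{M^n}\ge\frac{\pi^2}{24}-C\Big(\kappa+\frac{m^2}{\lambda^2}+\frac1m+\frac{\ln\lambda}\lambda\Big).\tag{20}$$

Let $\lambda\ge\Delta$ be large, and choose $m=\lambda^{4/5}$ and $\kappa=\lambda^{-2/5}$. Then $\delta\le8\lambda^{-4/5}$, and

$$A=\frac{2\sinh(\kappa\ln\lambda)}\kappa+O\Big(\frac\delta\kappa+\frac1\lambda\Big)=2\ln\lambda+O(\lambda^{-2/5}).$$

By (19) and (20) we may take $\Theta=\pi^2/12+O(\lambda^{-2/5})$. Solving (15) with equality and comparing with (5), we find

$$\Psi=\Phi(\lambda)+O(\lambda^{-2/5}).\tag{21}$$

For $\lambda\ge\lambda_*(\mu)$, Eq. (6) then gives

$$\lambda-\mu\Psi\ge\tfrac12\big(\lambda-\lambda_*(\mu)\big)-O(\mu^{3/5}).$$

This is positive under the hypothesis of Result B, which is therefore proved.

## 5 Delocalization on the Bethe lattice

We now take box disorder. The diagonal resolvent at the root of the tree with branching number $K$ satisfies

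$$\Gamma=\frac1{\epsilon-E-i\eta-\sum_{i=1}^K\Gamma_i},\qquad\operatorname{Im}\Gamma=|\Gamma|^2\Big(\eta+\sum_i\operatorname{Im}\Gamma_i\Big),\tag{22}$$

where the $\Gamma_i$ are iid copies of $\Gamma$, independent of $\epsilon$. For almost every $E$, the limit $\eta\downarrow0$ almost surely exists and is finite and nonzero. We fix such an $E$, *assume that the limit is almost surely real*, and derive a lower bound on $\lambda$.

The mechanism is the resonant delocalization of [10], from which we also borrow the use of quantiles of $\operatorname{Im}\Gamma$. The sharp criterion of [10] requires unbounded potentials, so we give a direct argument. It rests on a path-reversal symmetry that goes back to [3].

### 5.1 A necessary condition for real self-energies

Fix $h\in[6,\lambda)$. At $\eta=0$, define

$$\zeta:=E+\sum_{j=2}^K\Gamma_j,\qquad p:=\mathbb P(|\zeta|\le\lambda-h).$$

On sequences of $n$ real locators we introduce the measure

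$$\nu_n(d\gamma):=1_{\{|\gamma_1|\le h/2\}}\,1_{\{|1/\gamma_n|\le h/2\}}\prod_{i=1}^{n-1}1_{\{|1/\gamma_i+\gamma_{i+1}|\le h\}}\prod_{i=1}^n\frac{d\gamma_i}{2|\gamma_i|},$$

and denote its total mass by $\mathcal N_n$. We show that

$$(Kp/\lambda)^n\,\mathcal N_n\le1\qquad\text{for all }n.\tag{23}$$

We may assume $p>0$.

**Rescaling the imaginary part.** Take $0<\theta<p/K$. For $\eta>0$, let $U=\frac12\ln(\operatorname{Im}\Gamma/\xi_\eta)$, where $\xi_\eta>0$ is a quantile chosen so that

$$\mathbb P(U>0)\le\theta\le\mathbb P(U\ge0).\tag{24}$$

Define $U_i$ from $\Gamma_i$ in the same way. Regard these variables as elements of the compact space $[-\infty,\infty]$, and take a subsequential limit $\eta\downarrow0$ of the joint law of all the variables.

In the limit, the pairs $(\Gamma_i,U_i)$ are iid copies of $(\Gamma,U)$, independent of $\epsilon$. Eq. (24) still holds, by the portmanteau theorem. From (22) we get

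$$\frac1\Gamma=\epsilon-\Gamma_1-\zeta,\qquad U\ge\ln|\Gamma|+\max_iU_i.\tag{25}$$

**A linear inequality.** Define

$$T(u,\sigma):=e^u\,\mathbb P(U>u,\ |\sigma+\Gamma|\le h),\qquad f(u):=e^u\,\mathbb P(U>u,\ |\Gamma|\le h/2).$$

Note that $T(u,\sigma)\ge f(u)$ for $|\sigma|\le h/2$.

For $N>1$ and a Borel set $\mathcal B\subset\{1/N\le|\gamma|\le N\}$, consider the events

$$\mathcal E_i:=\{\Gamma\in\mathcal B,\ \ U_i>u-\ln|\Gamma|,\ \ U_j\le0\text{ for all }j\ne i\}.$$

They have equal probabilities, each implies $U>u$, and they are disjoint if $u\ge\ln N$.

To bound $\mathbb P(\mathcal E_1)$, we change variables from $\epsilon$ to $\gamma=\Gamma$. Given the descendants, $\gamma$ has the density $\gamma^{-2}\rho(1/\gamma+\Gamma_1+\zeta)$. This equals $1/(2\lambda\gamma^2)$ when $|\zeta|\le\lambda-h$ and $|1/\gamma+\Gamma_1|\le h$. The conditions on $\zeta$ and on $U_2,\dots,U_K$ are independent of $(\Gamma_1,U_1)$, and they hold with probability at least $p_\theta:=p-K\theta$. Thus, for $u\ge\ln N$,

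$$e^u\,\mathbb P(U>u,\ \Gamma\in\mathcal B)\ge\frac{Kp_\theta}\lambda\int_{\mathcal B}\frac{d\gamma}{2|\gamma|}\,T\big(u-\ln|\gamma|,\,1/\gamma\big).\tag{26}$$

Without the factor $K$, this holds for every real $u$.

**Positivity.** Given the descendants, $|\Gamma|\le2/\lambda$ with probability at least $1/2$. Since $\mathbb P(U_1\ge0)>0$, Eq. (25) shows that $f(u)>0$ for all sufficiently negative $u$.

Now use (26) without the factor $K$, with $\mathcal B=[2,3]$. It extends the positivity of $f$ from any half-line $u\le u_0$ to $u\le u_0+\ln2$. Hence $f>0$ everywhere.

**Reversing the path.** Let $\nu_{n,N}$ be the restriction of $\nu_n$ to the set where $1/N\le|\gamma_i|\le N$ for all $i$, and put $D=\sum_i\ln|\gamma_i|$. Iterating (26) $n$ times gives

$$1\ge\Big(\frac{Kp_\theta}\lambda\Big)^n\int\nu_{n,N}(d\gamma)\,\frac{f(u-D)}{f(u)}\qquad\text{for }u\ge n\ln N.$$

Integrate $u$ over an interval of length $\ell$ inside this range, keeping only the points for which $u-D$ also lies in the interval. The map

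$$(u,\gamma_1,\dots,\gamma_n)\mapsto(u-D,\,1/\gamma_n,\dots,1/\gamma_1)$$

preserves this domain and the measure $du\,\nu_{n,N}(d\gamma)$, and it inverts the ratio $f(u-D)/f(u)$. We may therefore replace the ratio by the mean of itself and its inverse, which is at least $1$. Since $|D|\le n\ln N$,

$$\ell\ge(Kp_\theta/\lambda)^n\,\nu_{n,N}(\mathbb R^n)\,(\ell-n\ln N).$$

Letting $\ell\to\infty$, then $N\to\infty$, then $\theta\to0$ proves (23).

### 5.2 Estimation of the weight of resonant paths

Introduce the positive operator

$$(\mathcal K\varphi)(\sigma):=\int_{|\sigma+\gamma|\le h}\varphi(1/\gamma)\,\frac{d\gamma}{2|\gamma|}.$$

With $\chi=1_{[-h/2,h/2]}$, we have

$$\mathcal N_n=\int_{|\gamma|\le h/2}(\mathcal K^{n-1}\chi)(1/\gamma)\,\frac{d\gamma}{2|\gamma|}.$$

Let $h$ be large and write $\Phi=\Phi(h)$. We use the test function

$$\varphi(\sigma):=\begin{cases}1+\dfrac1{2\Phi}\ln\Big(1-\dfrac{\sigma^2}{h^2}\Big)&\text{if }|\sigma|\le h-1,\\[2mm]\dfrac1{2\Phi}\ln\dfrac{|\sigma|+h}{|\sigma|-h}&\text{if }|\sigma|\ge h+1,\end{cases}$$

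with $\varphi=0$ in between. It is at least $3/4$ in the first region, and at least $1-h^{-2}$ on $[-1,1]$.

**Outside the band.** For $|\sigma|\ge h+1$, every $\gamma$ in the integral has $|\gamma|\ge1$. Hence $\mathcal K\varphi(\sigma)\ge(1-h^{-2})\,\Phi\,\varphi(\sigma)$.

**Inside the band.** For $|\sigma|\le h-1$, the region $|\gamma|\ge1$ contributes at least $\frac12(1-h^{-2})\ln(h^2-\sigma^2)$. The region $|\gamma|<1$ contributes

$$\int_1^\infty\varphi(x)\frac{dx}x\ge\ln h+\frac1{2\Phi}\left[\int_0^1\ln(1-z^2)\frac{dz}z+\int_1^\infty\ln\frac{z+1}{z-1}\,\frac{dz}z\right]-\frac Ch.$$

The two integrals equal $-\pi^2/12$ and $\pi^2/4$. Adding the contributions and using (5),

$$\mathcal K\varphi(\sigma)\ge2\ln h+\frac{\pi^2}{12\Phi}+\frac12\ln\Big(1-\frac{\sigma^2}{h^2}\Big)-\frac Ch=\Phi\,\varphi(\sigma)-\frac Ch.$$

**Growth rate.** We have shown that $\mathcal K\varphi\ge(1-C/h)\,\Phi\,\varphi$ everywhere. Moreover $\mathcal K\chi(\sigma)\ge(h-2/h)/(h+|\sigma|)$, which dominates a positive multiple of $\varphi$. It follows that $\liminf_n\mathcal N_n^{1/n}\ge(1-C/h)\Phi(h)$. Then (23) gives

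$$Kp\,(1-C/h)\,\Phi(h)\le\lambda.\tag{27}$$

### 5.3 Estimation of the transition point

Let $K$ be large, $K\le\lambda\le\lambda_*(K)$ and $|E|\le\sqrt\lambda$. Choose $h=\lambda-2\sqrt\lambda$ and put $\tau:=K\Phi(\lambda)/\lambda$.

Since $\mathbb P(|\Gamma|>x)\le1/(\lambda x)$, Markov's inequality gives

$$1-p\le\frac K{\sqrt\lambda}\,\mathbb E\min(|\Gamma|,\sqrt\lambda)\le\frac{K(1+\frac32\ln\lambda)}{\lambda^{3/2}}\le\frac\tau{\sqrt\lambda}.$$

Eq. (27) therefore implies

$$\tau\,(1-\tau\lambda^{-1/2})(1-C\lambda^{-1/2})\le1.$$

Because $\tau\le\Phi(\lambda)=o(\sqrt\lambda)$, this forces first $\tau\le2$, and then $\tau\le1+C\lambda^{-1/2}$. The first bound gives $\lambda\ge4K$, so (6) applies:

$$\tfrac12\big(\lambda_*(K)-\lambda\big)\le K\Phi(\lambda)-\lambda\le C\sqrt\lambda\le C\sqrt{K\ln K}.$$

This contradicts the hypothesis of Result C if the constant there is large enough. Under that hypothesis, $\Gamma(E+i0)$ is thus not almost surely real.

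By (22), the probability that it is real equals its own $K$-th power, so this probability is zero. At every site $x$ of the Bethe lattice, it follows that $\operatorname{Im}\langle x|(H-E-i0)^{-1}|x\rangle>0$ almost surely, for almost every $|E|<\sqrt\lambda$.

For independent site energies with a density, this property implies that the spectrum in the interval is almost surely purely absolutely continuous [10, Prop. 2.2]. The spectral density is positive almost everywhere there, so the whole interval belongs to the spectrum. This proves Result C, and with it (2).

**Remark on finite dimensions.** We have proved sharpness only on the Bethe lattice. Whether $W_c\sim8d\ln d$ on $\mathbb Z^d$ is left open. In $d=3$ our bound is still far above the numerical value $W_c\approx16.5$ [19].

**Remark on many-body systems.** Eq. (14) also holds on finite graphs, such as the hypercube of configurations of $N$ spins in a transverse field. With independent configuration energies, this is the quantum random energy model. For $\lambda\ge(2+\varepsilon)N\ln N$ and $N$ large, (21) keeps $qN$ below a constant smaller than $1$. The mean correlator, summed over all configurations more than $r$ spin flips away, is then at most $C_\varepsilon|I|\lambda(qN)^r$. For the locally interacting fermions also treated in [1], the configuration energies are strongly correlated. Our argument does not apply there, and we make no claim about that transition.
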